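\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{notation}{Notation}

\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\F{{\mathbb F}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Prob{{\mathbb P}}
\def\eps{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[The Shannon--McMillan--Breiman theorem and property (T)]{The Shannon--McMillan--Breiman theorem for balls in hyperbolic groups and Kazhdan's property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
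Let a non-elementary hyperbolic group, with any word metric, act on a probability space preserving the measure. We prove that the normalized information of a finite partition over balls and over spheres converges in $L^1$ along residue classes of radii. The convergence holds almost everywhere if the action has a spectral gap. If the group does not have property (T), we construct an ergodic action in which almost everywhere convergence over balls fails along every arithmetic progression. Thus the Shannon--McMillan--Breiman theorem for balls holds in all ergodic actions of a non-elementary hyperbolic group if and only if the group has property (T). In particular it fails for free groups and for automorphism-invariant random fields on regular trees.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a non-elementary Gromov hyperbolic group with a finite symmetric generating set. Write $|g|$ for the word length, $d$ for the left-invariant word metric, and $S_n$, $B_n$ for the sphere and the ball of radius $n$ about the identity $e$.

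Let $\Gamma$ act on a standard probability space $(X,\mu)$ by measure-preserving transformations, and let $\alpha:X\to\cA$ be a measurable map to a finite alphabet. For a finite set $E\subset\Gamma$ put $\alpha^E(x)=(\alpha(g^{-1}x))_{g\in E}$. The \emph{information} and the \emph{entropy} of $E$ are
$$I(E)(x)=-\log\mu\{x':\ \alpha^E(x')=\alpha^E(x)\},\qquad H(E)=\int I(E)\,d\mu .$$
For an action of $\Z$, the theorems of Shannon, McMillan and Breiman say that $I(B_n)/|B_n|$ converges in $L^1$ and almost everywhere. Our aim is to find out how much of this survives in a hyperbolic group, where a definite proportion of every ball lies on its boundary.

\begin{defn}
An ergodic action has a \emph{spectral gap} if the space of mean zero functions in $L^2(X,\mu)$ has no almost invariant unit vectors.
\end{defn}

\begin{thm}\label{thm:main}
There are an integer $p\ge1$ and a normal subgroup $\Gamma_0$ of finite index, depending only on $\Gamma$ and its generators, with the following property. For every action, every $\alpha$ and every residue $r$ modulo $p$, there is a $\Gamma_0$-invariant function $h_r$ such that
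$$\frac{I(B_n)}{|B_n|}\longrightarrow h_r\quad\text{in $L^1$ as $n\to\infty$, $n\equiv r\pmod p$.}$$
If the action is ergodic and has a spectral gap, the convergence holds almost everywhere. Both statements also hold, with other limits, for $I(S_n)/|S_n|$.
\end{thm}

The assumption of a spectral gap cannot be dropped in any group where it is not automatic.

\begin{thm}\label{thm:fail}
Suppose that $\Gamma$ does not have property (T). There is $\tau>0$ such that for all $m\ge1$ and $\eps>0$ there is an ergodic shift-invariant measure on $\cA^\Gamma$, where $|\cA|=2^m$ and $\alpha(x)=x(e)$, for which almost everywhere
$$\min_r h_r\ge(1-\eps)\log|\cA|,\qquad\text{while}\qquad \liminf_{n\to\infty}\frac{I(B_{an+b})}{|B_{an+b}|}\le(1-\tau)\log|\cA|$$
for all integers $a\ge1$, $b\ge0$.
\end{thm}

Every ergodic action of a Kazhdan group has a spectral gap, so we obtain:

\begin{cor}\label{cor:T}
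For a non-elementary hyperbolic group with any word metric the following are equivalent:
\begin{enumerate}
\item $\Gamma$ has property (T);
\item for every ergodic action and every $\alpha$, the sequence $I(B_n)/|B_n|$ converges almost everywhere along each residue class modulo $p$;
\item for every ergodic action and every $\alpha$, it converges almost everywhere along some infinite arithmetic progression.
\end{enumerate}
\end{cor}

\begin{remark}
If $\Gamma_0$ acts ergodically, then $h_r$ is the constant $\lim H(B_n)/|B_n|$. Residue classes cannot be avoided: on a free group, toss a coin to select the even or the odd vertices, and put independent bits on those and zeros on the others. We prove Theorem \ref{thm:fail} for balls only, and we do not treat infinite alphabets.
\end{remark}

\begin{notation}
We fix an integer $\delta\ge1$ such that every vertex on a side of a geodesic triangle is within $\delta$ of a vertex on the other two sides, and such that the Gromov product $(g|h)=\frac12(|g|+|h|-d(g,h))$ satisfies $(g|h)\ge\min\{(g|y),(y|h)\}-\delta$. By Coornaert's theorem \cite{Co} there is $\lambda>1$ with $\lambda^n\le|S_n|\le|B_n|\le C\lambda^n$. Geodesics from $e$ to $y$ and to $w$ stay close up to time $(y|w)$, so
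\begin{equation}\label{eq:shadow}
\#\{y\in B_n:\ (y|w)\ge t\}\le C\lambda^{n-t}\qquad(w\in\Gamma,\ t\ge0).
\end{equation}
If $Q\ge0$ is a function on $\cA^E$ with sum at most $1$, then $\int Q(\alpha^E)e^{I(E)}d\mu\le1$. Hence
\begin{equation}\label{eq:barron}
\mu\{I(E)>-\log Q(\alpha^E)+t\}\le e^{-t},
\end{equation}
an inequality often called Barron's lemma. We mostly apply it with $t=2\log n$, together with the Borel--Cantelli lemma.
\end{notation}

\subsection{Historical remarks}

Spherical averages on free groups were introduced by Arnold and Krylov \cite{AK}. Their pointwise convergence along even radii is due to Nevo and Stein \cite{NS} in $L^q$ for $q>1$, and to Bufetov \cite{Bu} in $L\log L$. Tao \cite{Ta}, building on an example of Ornstein \cite{Or}, showed that it fails in $L^1$. Bowen, Bufetov and Romaskevich \cite{BBR} proved mean convergence of Markovian spherical averages without assuming reversibility, with hyperbolic groups as their motivation. For general hyperbolic groups there are the pointwise theorem of Fujiwara and Nevo \cite{FN} under exponential mixing, Ces\`aro convergence \cite{BKK,PS}, and the theorems of Bowen and Nevo \cite{BN} on spherical shells. Fuchsian groups were treated by Bufetov, Klimenko and Series \cite{BKS}.

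All these results concern sums of a fixed function, and less is known about information. For amenable groups, mean convergence was proved by Kieffer \cite{Ki}, and pointwise convergence by Ornstein and Weiss \cite{OW} and Lindenstrauss \cite{Li}. For non-amenable groups, Nevo and Pogorzelski \cite{NP} proved a Shannon--McMillan--Breiman theorem along random sets coming from an amenable equivalence relation, such as horospherical balls. These sets are much smaller than the metric balls that contain them.

The closest earlier work concerns random fields on a regular tree whose law is invariant under all parity-preserving automorphisms. Berger and Ye \cite{BY,YB} proved that the entropy rate exists and that, in the ergodic case, the normalized information converges in probability. They left almost sure convergence open. Pogorzelski and Zimmermann \cite{PZ} obtained it along spheres of even radius under a quantitative mixing condition. We know of no earlier theorem of either kind for balls in a general hyperbolic group.

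Several of our tools are borrowed. Random orders are from \cite{Ki}, and squeezing the information between two ergodic averages is the idea of Algoet and Cover \cite{AC}. The use of \cite{AL} to study the components of a geodesic automaton is from \cite{GMM}. The cascade of slowly varying functions in \S\ref{sec:fail} is in the spirit of \cite{Or,Ta} and of Besicovitch's sets with null projections, and the linear codes there are found by the Gilbert--Varshamov argument.

\subsection{Examples}

\subsubsection{Actions with a spectral gap}
Since $\Gamma$ is non-amenable, every factor of an i.i.d.\ process on $\Gamma$ has a spectral gap. Theorem \ref{thm:main} therefore gives almost sure equipartition for all such processes, however slowly their correlations decay. It does the same for every ergodic process on a cocompact lattice in $\mathrm{Sp}(n,1)$, $n\ge2$, since these lattices are hyperbolic and have property (T).

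\subsubsection{Random fields on a tree}
The question left open by Berger and Ye has a negative answer.

\begin{cor}\label{cor:tree}
On the regular tree of any degree $\ell\ge3$ there is a random field with finitely many values, invariant and ergodic under the parity-preserving automorphisms, for which $I(B_n)/|B_n|$ almost surely diverges along every infinite arithmetic progression.
\end{cor}

\begin{proof}
The tree $\mathbb T$ is the Cayley graph of the free product $\Gamma$ of $\ell$ groups of order two, which does not have property (T). Take $\mu$ from Theorem \ref{thm:fail} with $\eps=\tau/2$ and $\tau m\log2>2\log\ell!$. Let $K$ be the stabilizer of $e$ in $\Aut(\mathbb T)$. Then $\Gamma$ is a lattice in $\Aut(\mathbb T)=K\Gamma$, so $\bar\mu=\int_Kk_*\mu\,dk$ is invariant and ergodic under $\Aut(\mathbb T)$.

The functions $I_{\bar\mu}(B_n)$ are $K$-invariant, and $K$ acts on $B_n$ through a group of order at most $(\ell!)^{|B_n|}$. With \eqref{eq:barron} this gives, $\mu$-almost everywhere and for all large $n$,
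$$I_\mu(B_n)-2\log n\le I_{\bar\mu}(B_n)\le I_\mu(B_n)+|B_n|\log\ell!\,.$$
Along any progression the upper and lower limits of $I_\mu(B_n)/|B_n|$ differ by more than $\log\ell!$. So the divergence persists for $\bar\mu$. The parity-preserving subgroup has at most two ergodic components. By martingale convergence, conditioning on one of them changes $I(B_n)(x)$ by a sequence that is almost surely bounded.
\end{proof}

\subsection{Outline of the argument}\label{sec:outline}

Represent each element of $\Gamma$ by its shortlex-least geodesic word. These words form an automatic structure \cite{Ep}. So there is a finite directed graph $G$, with vertex set $V$, an initial vertex $v_0$ from which every vertex can be reached, and a labeling $\cL$ of the edges by generators, whose paths from $v_0$ spell each of these words exactly once. For fixed $u$ and $i$, the words with $|gu|-|g|=i$ form a regular language. Refining $G$, we may therefore assume that the last vertex of the path of $g$ determines $|gu|-|g|$ for all $u\in B_\delta$.

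For a unitary representation $\pi$ of $\Gamma$ on $\cH$, define an operator $P$ on $\cH^V$ by
$$(PF)_v=\lambda^{-1}\sum_{q:\,v\to v'}\pi(\cL(q))F_{v'},$$
where the sum is over the edges leaving $v$. For an action we take $\pi(g)f(x)=f(g^{-1}x)$. Our first tool is a counterpart, for this graph, of the main theorem of \cite{BBR}.

\begin{thm}\label{thm:op}
There are $p\ge1$ and a normal subgroup $\Gamma_0$ of finite index such that the following holds for every $\pi$. Let $\cH_1$ be the space of $\Gamma_0$-invariant vectors and $\cH_0$ its orthogonal complement.
\begin{enumerate}
\item On $\cH_1^V$, the operators $P^{pn}$ converge in norm exponentially fast.
\item On $\cH_0^V$, the operators $P^n$ tend strongly to zero. If $\cH_0$ has no almost invariant unit vectors for $\Gamma_0$, they tend to zero in norm exponentially fast.
\end{enumerate}
\end{thm}

The second tool says that separated sectors of a sphere are nearly independent, with a summable error, in every action. Fix a width $W\ge1$ and put $D_n=\{g:\ n-W<|g|\le n\}$.

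\begin{thm}\label{thm:sectors}
For all $\eps>0$ and $K$ there are $K'$ and, for all large $n$, disjoint sets $Y_{n,i}\subset D_n$ such that:
\begin{enumerate}
\item each $Y_{n,i}$ has diameter at most $2n-K$;
\item all but $\eps|D_n|$ points $g\in D_n$ are \emph{inner}, meaning that one of the $Y_{n,i}$ contains $\{y\in D_n:\ d(g,y)\le2n-K'\}$;
\item for every action and every $\alpha$,
$$\sum_n\lambda^{-n}\Big(\sum_iH(Y_{n,i})-H\Big(\bigcup_iY_{n,i}\Big)\Big)<\infty .$$
\end{enumerate}
\end{thm}

We prove these theorems in \S\ref{sec:op} and \S\ref{sec:sectors}. In \S\ref{sec:main} we write the information of a sector as a sum of contributions from all scales. The contributions are square summable, and a spectral gap turns this into almost everywhere convergence.

Without a gap, one can assign to each point of $\Gamma$ a radius so that a typical point of a large ball lies in the outermost layer of none of the resulting balls. In \S\ref{sec:fail} we impose linear relations that lower the information of all these balls at once, at almost no cost in entropy.

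\section{Proof of Theorem \ref{thm:op}}\label{sec:op}

A strongly connected component of $G$ is \emph{maximal} if its adjacency matrix has spectral radius $\lambda$. Its vertices are also called maximal. Since $|S_n|\asymp\lambda^n$, maximal components exist and no path joins two of them. There is $\theta<1$ such that
\begin{equation}\label{eq:paths}
\#\{\text{paths of length }k\}\le C\lambda^k,\qquad
\#\{\text{those with no maximal vertex}\}\le C(\theta\lambda)^k .
\end{equation}
In particular $\sup_n\|P^n\|<\infty$.

We use the growth quasi-tightness theorem of Arzhantseva and Lysenok \cite{AL}: there is $c$ such that, for every $g\in\Gamma$, the elements whose geodesic word has no subword with value in $B_cgB_c$ have exponential growth rate less than $\lambda$.

\begin{lem}\label{lem:loops}
Let $v$ be a maximal vertex. The subgroup $\Delta_v\le\Gamma\times\Z$ generated by the pairs $(\cL(q),|q|)$, where $q$ is a loop at $v$, has finite index.
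\end{lem}

\begin{proof}
The labels of paths in the component of $v$ have growth rate $\lambda$. So for each $g$ some path in this component has label in $B_cgB_c$. Closing it to a loop $q$ at $v$, we get $g=a\cL(q)b$ with $a,b$ in a fixed finite set. Thus finitely many cosets of conjugates of the projection $\Gamma_v\le\Gamma$ of $\Delta_v$ cover $\Gamma$. By B.~H.~Neumann's lemma, $\Gamma_v$ has finite index.

It remains to show that $\Delta_v$ meets $\{e\}\times\Z$ nontrivially. Otherwise $\Delta_v$ is the graph of a homomorphism $\phi:\Gamma_v\to\Z$. Let $N$ be the normal core of $\Gamma_v$. For $g=a\cL(q)b$ in $[N,N]$ we have $\cL(q)=(a^{-1}ga)(a^{-1}b^{-1})$, so $|q|=\phi(a^{-1}b^{-1})$ is bounded. Then $[N,N]$ is finite, which contradicts the non-amenability of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:op}]
Choose $\Gamma_0$ normal of finite index and $p$ so that $\Gamma_0\times p\Z$ lies in every $\Delta_v$.

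Suppose that $PF=zF$ with $F\ne0$ and $|z|=1$. Take a component on which $F$ is not identically zero and from which no other such component can be reached. On it, $\|F_v\|\le\lambda^{-1}\sum_{v\to v'}\|F_{v'}\|$. By the Perron--Frobenius theorem the component is maximal, all these inequalities are equalities, and every $F_v$ there is nonzero. Strict convexity gives
$$\pi(\cL(q))F_{v'}/\|F_{v'}\|=zF_v/\|F_v\|$$
for each of its edges $q:v\to v'$. Hence $\pi(g)F_v=z^nF_v$ for all $(g,n)\in\Delta_v$. So $z^p=1$, and $F_v$ is $\Gamma_0$-invariant.

A spectral value of $P$ of modulus one is an approximate eigenvalue, hence an eigenvalue for an ultrapower of $\pi$. It is therefore a $p$-th root of unity. On $\cH_1^V$ the operator $P$ is a direct sum of copies of finitely many power-bounded matrices, and (1) follows.

By the Katznelson--Tzafriri theorem \cite{KT}, $\|P^{pn}(1-P^p)\|\to0$. By the mean ergodic theorem, $P^{pn}$ then converges strongly to a projection onto the fixed space of $P^p$. On $\cH_0^V$ this space is zero, because $P$ has no eigenvalue of modulus one there. Finally, if $\cH_0$ has no almost invariant unit vectors for $\Gamma_0$, then its ultrapower has no nonzero $\Gamma_0$-invariant vector. So $P$ has spectral radius less than one on $\cH_0^V$.
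\end{proof}

\begin{lem}\label{lem:gap}
If an ergodic action has a spectral gap, then $\cH_0\subset L^2(X)$ has no almost invariant unit vectors for $\Gamma_0$.
\end{lem}

\begin{proof}
Otherwise one of the finitely many ergodic components of $\Gamma_0$ has no spectral gap. By the theorem of Rosenblatt and Schmidt \cite{Ro,Sc}, there are then sets $A_k$ with $0<\mu(A_k)\to0$ and $\mu(gA_k\triangle A_k)=o(\mu(A_k))$ for $g\in\Gamma_0$. The unions of their translates by a set of coset representatives have the same property for $\Gamma$. This contradicts the gap.
\end{proof}

\section{Proof of Theorem \ref{thm:sectors}}\label{sec:sectors}

\subsection{Construction of the sectors}
Take $w\in\Gamma$ whose path ends at a maximal vertex, with $|w|>2\delta$. By \eqref{eq:shadow} we may take $w$ so long that the points with $(y|w)\ge|w|/2-\delta$ form at most a proportion $\eps/2$ of $D_n$.

For small $a>0$ there is a totally bounded metric $\varrho$ on $\Gamma$ with $\varrho(g,h)\asymp e^{-a(g|h)}$ for $g\ne h$ \cite{GH}. Choose $\rho>0$ so that $0<\varrho(g,h)\le4\rho$ implies $(g|h)\ge\max\{K,|w|\}$. Let $\xi_1,\dots,\xi_M$ be a $\rho$-net, and put $s=\eps\rho/(8M)$.

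Averaging over $t\in[\rho,2\rho]$, we find for each $n$ a value of $t$ such that at most $\frac\eps2|D_n|$ points $g\in D_n$ have $|\varrho(g,\xi_i)-t|\le2s$ for some $i$. Set
$$Y_{n,i}=\{g\in D_n:\ \varrho(g,\xi_i)<t-s,\ \ \varrho(g,\xi_l)>t+s\text{ for all }l<i\},$$
and discard those sets that contain a point with $(y|w)\ge|w|/2$. All points of a discarded set satisfy $(y|w)\ge|w|/2-\delta$.

On $D_n$ we have $2n-2W\le d(g,h)+2(g|h)\le2n$. This gives (1). It also gives (2), with $K'$ so large that $d(g,y)\le2n-K'$ implies $\varrho(g,y)\le s$. Distinct sets are at $\varrho$-distance at least $2s$, so
\begin{equation}\label{eq:apart}
d(Y_{n,i},Y_{n,l})\ge2n-C_1\qquad(i\ne l)
\end{equation}
with $C_1$ independent of $n$.

\subsection{Summability}
Put $Y_n=\bigcup_iY_{n,i}$ and $c_n=\sum_iH(Y_{n,i})-H(Y_n)$. This is the sum over $i$ of the mutual information between $Y_{n,i}$ and the preceding sets. It is therefore nonnegative and can only increase when the sets are enlarged. It is also unchanged by left translation. We will place many translates of the $Y_n$ near one large sphere, in a nested way.

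Fix $N$. For $n\le N-|w|$ consider the elements $z\in S_{N-n}$ such that the word of $z^{-1}$ begins with that of $w$. There are at least $c\lambda^{N-n}$ of them, because $w$ ends at a maximal vertex. For such $z$ and $y\in Y_n$ we have $(z^{-1}|y)\le|w|/2+\delta$. Hence there is $C_2$, independent of $N$ and $n$, such that
$$zy\in\Omega:=\{g:\ N-C_2\le|g|\le N\},\qquad (z|zy)\ge N-n-C_2 .$$
Since $d(g,h)=2N-2(g|h)+O(1)$ on $\Omega$, hyperbolicity gives a constant $C_3$ with
\begin{equation}\label{eq:ultra}
d(g_0,g_3)\le\max_{0\le i<3}d(g_i,g_{i+1})+C_3\qquad(g_0,\dots,g_3\in\Omega).
\end{equation}

Let $L$ be a large constant and let $Z_n$ be a maximal $L$-separated set of the above elements $z$. Then $|Z_n|\ge c\lambda^{N-n}/|B_L|$. For distinct $z,z'\in Z_n$ we have $(z|z')\le N-n-L/2$. If $L$ is large, it follows that $(zy|z'y')\le N-n-L/2+2\delta$ for $y,y'\in Y_n$, and so $d(zY_n,z'Y_n)\ge2n$. We also require $2L>C_1+C_3$.

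Start with the partition of $\Omega$ into points, and let $n$ increase through one residue class modulo $L$. At step $n$, for each $z\in Z_n$, merge all cells that meet $zY_n$. We claim that after step $n$ all cells have diameter at most $2n+C_3$. Indeed, before the step their diameters are at most $2(n-L)+C_3<2n-C_1$. By \eqref{eq:apart} and the choice of $Z_n$, no cell meets two of the sets $zY_{n,i}$. The claim now follows from \eqref{eq:ultra}.

Consider the sum of $H$ over the cells. In the merger at $z$, first unite the cells meeting $zY_{n,i}$ for each $i$, which does not increase this sum, and then unite the resulting sets, which lowers it by at least $c_n$. The sum starts at no more than $|\Omega|\log|\cA|$ and stays nonnegative. Thus
$$\sum_n|Z_n|\,c_n\le C\lambda^N\log|\cA|$$
over each residue class. Dividing by $\lambda^N$ and letting $N\to\infty$ proves (3). \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

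We first treat the shells $D_n$ of a fixed width $W$. Constants $C$ may depend on $W$, but not on the parameters $\eta$, $K$, $R$ introduced below.

\subsection{Predictions}
Fix $0<\eta<1/2$, and order $\Gamma$ at random using independent uniform labels. For $g\in\Gamma$ and a finite set $E$, let $p_a(g,E)$ be the conditional probability that the symbol at $g$ is $a$, given the symbols at the points of $E$ that precede $g$. With $\mathbb E$ denoting the average over orders, put
$$J(g,E)(x)=-\mathbb E\log\big(\eta+p_{\alpha(g^{-1}x)}(g,E)(x)\big),\qquad
u(g,E)=\mathbb E\sum_{a\in\cA}\|p_a(g,E)\|_2^2 .$$
Then $|J|\le\log(1/\eta)$, $0\le u\le1$ and $J(g,E)=\pi(g)J(e,g^{-1}E)$. The chain rule, averaged over orders, gives
\begin{equation}\label{eq:chain}
I(E)\ge\sum_{g\in E}J(g,E).
\end{equation}
The function $\log(\eta+\cdot)$ is $\eta^{-1}$-Lipschitz on $[0,1]$. By orthogonality of martingale increments,
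\begin{equation}\label{eq:mart}
\|J(g,E')-J(g,E)\|_2^2\le\eta^{-2}\big(u(g,E')-u(g,E)\big)\qquad(E\subset E').
\end{equation}

For $g\in D_n$ and $k\le|g|$, let $q_k(g)$ consist of the last $k$ edges of the path of $g$, and put
$$E_k(g)=\{y\in D_n:\ d(g,y)\le2(k-W-\delta)\}.$$

\begin{lem}\label{lem:local}
The set $g^{-1}E_k(g)$ depends only on $q_k(g)$ and on $j=n-|g|$.
\end{lem}

\begin{proof}
Let $a$ be the point of the geodesic of $g$ at distance $k$ from $g$. Put
$$\beta(y)=\min_{b\in aB_\delta}\big(|b|+d(b,y)\big)\ge|y|.$$
By the choice of $G$, the number $\beta(y)-|g|$ is determined by $q_k(g)$ and $g^{-1}y$. Suppose that $d(g,y)\le2(k-W-\delta)$. If $a$ is within $\delta$ of a geodesic from $e$ to $y$, then $\beta(y)=|y|$. Otherwise $a$ is within $\delta$ of a geodesic from $g$ to $y$. Then $d(a,y)\le k-2W$, and $|y|\le\beta(y)\le n-2W$. In both cases $y\in D_n$ if and only if $n-W<\beta(y)\le n$.
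\end{proof}

We may thus write $f(q)=J(e,g^{-1}E_k(g))$ and $u(q)=u(e,g^{-1}E_k(g))$ for $q=q_k(g)$. The index $j$, which takes $W$ values, is suppressed. If $q^-$ is $q$ without its first edge, then $u(q^-)\le u(q)$.

Let $V_1$ be the set of vertices that can be reached from a maximal vertex, including the maximal ones. Put
$$\eps_k=\lambda^{-k}\sum_j\ \sum_{|q|=k,\ q\text{ starts in }V_1}\big(u(q)-u(q^-)\big).$$

\begin{lem}\label{lem:sum}
$\sum_k\eps_k<\infty$.
\end{lem}

\begin{proof}
A path starting at a non-maximal vertex of $V_1$ contains no maximal vertex. By \eqref{eq:paths}, such paths contribute $O(\theta^k)$.

Now fix $j$ and a maximal component, with positive left Perron eigenvector $l$. Write $l(q)$ for its value at the first vertex of $q$. With sums over paths of length $k$ starting in the component, put $a_k=\lambda^{-k}\sum l(q)u(q)$. This sequence is bounded. Keeping only the paths whose first edge stays in the component, we get $\lambda^{-k}\sum l(q)u(q^-)\ge a_{k-1}$. So
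$$\lambda^{-k}\sum l(q)\big(u(q)-u(q^-)\big)\le a_k-a_{k-1},$$
and these terms are summable.
\end{proof}

\subsection{Comparison with an ergodic average}
For an integer $R$ put
$$\Lambda_{n}=\sum_{g\in D_n}J(g,E_R(g)).$$
By Lemma \ref{lem:local}, the contribution of $S_m$ to this sum is $\lambda^m(P^{m-R}F)_{v_0}$, where $F$ depends only on $n-m$. By Theorem \ref{thm:op}, $\Lambda_n/|D_n|$ converges in $L^2$ along each residue class modulo $p$, and the limit is $\Gamma_0$-invariant. Here the trivial representation takes care of $|D_n|/\lambda^n$. If the action has a spectral gap, the convergence is exponentially fast by Lemma \ref{lem:gap}, and so holds almost everywhere.

\begin{prop}\label{prop:compare}
If $R$ is large enough, depending on $\eta$, then
$$\limsup_n\frac{\|I(D_n)-\Lambda_n\|_1}{|D_n|}\le(|\cA|+5)\eta .$$
If the action is ergodic with a spectral gap, the same bound holds almost everywhere for $\limsup_n|I(D_n)-\Lambda_n|/|D_n|$.
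\end{prop}

\begin{proof}
\emph{Upper bound.} For a fixed order, consider the product over $g\in D_n$ of the predictions $(\eta+p_a(g,E_R(g)))/(1+\eta|\cA|)$, with an arbitrary probability vector used after a pattern of measure zero. This is a probability distribution on $\cA^{D_n}$. The geometric mean $Q_n$ of these distributions over all orders has sum at most $1$, and
\begin{equation}\label{eq:code}
-\log Q_n(\alpha^{D_n})=\Lambda_n+|D_n|\log(1+\eta|\cA|).
\end{equation}
By \eqref{eq:barron}, $I(D_n)\le\Lambda_n+\eta|\cA||D_n|+o(\lambda^n)$, both in $L^1$ and almost everywhere.

\emph{Lower bound.} Call $g$ \emph{regular} if its path is in $V_1$ after $K$ steps. By \eqref{eq:paths} we can fix $K$ so that, for large $n$, all but $\eta^2|D_n|$ points of $D_n$ are regular. A given path of length $k$ is the final segment of at most $C\lambda^{n-k}$ points of $D_n$. So for $0\le k_1(g)\le k_2(g)\le|g|-K$ depending only on $|g|$,
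\begin{equation}\label{eq:incr}
\sum_{g\in D_n\text{ regular}}\big(u(q_{k_2}(g))-u(q_{k_1}(g))\big)\le C\lambda^n\sum_{\min k_1<k\le\max k_2}\eps_k .
\end{equation}

Apply Theorem \ref{thm:sectors} with $\eps=\eta^2$ and with $2(K+2W+\delta)$ in place of $K$. There is then $K''>K$ such that the sector $Y(g)$ of every inner point $g$ satisfies
$$E_{|g|-K''}(g)\subset Y(g)\subset E_{|g|-K}(g).$$
Define
\begin{align*}
\Theta_n&=\sum_iI(Y_{n,i})-I(Y_n),\\
\Xi_n&=\sum_{g\text{ regular and inner}}\big|J(g,Y(g))-J(g,E_{|g|-K}(g))\big|,\\
\Psi_n&=\sum_{g\text{ regular}}\big(J(g,E_{|g|-K}(g))-J(g,E_R(g))\big).
\end{align*}
Use $I(D_n)\ge I(Y_n)$ and apply \eqref{eq:chain} to each sector. Points that are not regular or not inner give at most $4\eta^2|D_n|$ further terms, each of size at most $\log(1/\eta)$. Hence
$$I(D_n)\ge\Lambda_n+\Psi_n-\Theta_n-\Xi_n-4\eta|D_n| .$$

By \eqref{eq:barron} for the product of the laws of the sectors, the negative part of $\Theta_n$ has integral at most $1$. So Theorem \ref{thm:sectors} gives $\sum_n\lambda^{-n}\|\Theta_n\|_1<\infty$. By \eqref{eq:mart}, \eqref{eq:incr} and the Cauchy--Schwarz inequality,
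$$\lambda^{-2n}\|\Xi_n\|_2^2\le C\eta^{-2}\!\!\sum_{n-W-K''<k\le n}\!\!\eps_k,\qquad
\lambda^{-2n}\|\Psi_n\|_2^2\le C\eta^{-2}\sum_{k>R}\eps_k .$$
The first bound is summable in $n$, by Lemma \ref{lem:sum}. Thus $\Theta_n$ and $\Xi_n$ are $o(\lambda^n)$ in $L^1$ and almost everywhere. Choose $R$ so that $\|\Psi_n\|_2\le\eta\lambda^n/[\Gamma:\Gamma_0]$. This proves the first assertion.

Now let the action be ergodic with a spectral gap. Write $\Psi_n=\Psi_n^1+\Psi_n^0$ with $\Psi_n^i\in\cH_i$. The $\Gamma_0$-invariant sigma-algebra is finite, with atoms of measure at least $1/[\Gamma:\Gamma_0]$. So $|\Psi^1_n|\le\eta\lambda^n$ almost everywhere.

The contribution of $S_m$ to $\Psi_n$ is
$$\lambda^m\sum_{k=R+1}^{m-K}\big(P^K\chi P^{m-K-k}F_k\big)_{v_0}.$$
Here $\chi$ is restriction to $V_1$, the vector $F_k$ vanishes outside $V_1$, and
$$(F_k)_v=\lambda^{-k}\sum_{|q|=k,\ q\text{ starts at }v}\pi(\cL(q))\big(f(q)-f(q^-)\big)\qquad(v\in V_1).$$
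By \eqref{eq:mart} and \eqref{eq:paths}, $\|F_k\|\le C\eta^{-1}\eps_k^{1/2}$. By Theorem \ref{thm:op} and Lemma \ref{lem:gap} there are $\theta_1<1$ and $C'$, independent of $n$, with
$$\lambda^{-n}\|\Psi_n^0\|_2\le C'\sum_{k\le n}\theta_1^{\,n-k}\eps_k^{1/2}.$$
The right side is the convolution of an $\ell^1$ sequence with an $\ell^2$ sequence, so it is square summable. Hence $\Psi_n^0=o(\lambda^n)$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Letting $\eta\to0$ in Proposition \ref{prop:compare}, we see that $I(D_n)/|D_n|$ is a Cauchy sequence in $L^1$ along each residue class, and almost everywhere in the presence of a gap. Its limit is a limit of $\Gamma_0$-invariant functions. For $W=1$ this is the statement about spheres.

For balls, apply \eqref{eq:barron} to the product of the law of $\alpha^{D_n}$ with the uniform law on $\cA^{B_{n-W}}$. It gives
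$$0\le I(B_n)-I(D_n)\le|B_{n-W}|\log|\cA|+o(\lambda^n)$$
in $L^1$ and almost everywhere. Since $|B_{n-W}|\le C\lambda^{-W}|B_n|$ with $C$ independent of $W$, it remains to let $W\to\infty$.
\end{proof}

Note that $h_r\le\log|\cA|$, by \eqref{eq:barron} for the uniform law. We record one more consequence of the proof.

\begin{lem}\label{lem:comp}
Let $\mu=\int\mu_\omega\,d\omega$ be the ergodic decomposition of an invariant measure on $\cA^\Gamma$. For almost every $\omega$ we have $h_r^\mu\le h_r^{\mu_\omega}$ almost everywhere with respect to $\mu_\omega$.
\end{lem}

\begin{proof}
Multiply the function $Q_n$ of \eqref{eq:code} by the uniform law on $\cA^{B_{n-W}}$. The resulting sequence is determined by $W$, $R$, $\eta$ and a finite table of predictions. Consider the countably many sequences for which $\eta$ and the table are rational. By \eqref{eq:barron}, $\mu$-almost everywhere each of them satisfies $I_\mu(B_n)\le-\log Q_n(\alpha^{B_n})+2\log n$ for large $n$.

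Given $\omega$ and $\eps$, the proof above, applied to $\mu_\omega$, shows that one of these sequences has
$$\limsup_{n\equiv r}\big\|-|B_n|^{-1}\log Q_n(\alpha^{B_n})-h_r^{\mu_\omega}\big\|_{L^1(\mu_\omega)}\le\eps .$$
Rounding the table is harmless because $\log(\eta+\cdot)$ is Lipschitz. Now apply Fatou's lemma along a subsequence on which $I_\mu(B_n)/|B_n|\to h_r^\mu$ holds $\mu$-almost everywhere.
\end{proof}

\section{Proof of Theorem \ref{thm:fail}}\label{sec:fail}

Throughout this section $\Gamma$ does not have property (T). We write $y^{(k)}$ for the point of the geodesic of $y$ at distance $k$ from $y$.

\subsection{Radii that are rarely seen}

\begin{defn}
Let $\Gamma$ act on a probability space $Z$, let $\nu:Z\to\N$ be bounded and measurable, and let $t\ge1$. A point $y\in\Gamma$ is \emph{$(\nu,t)$-caught} at $z\in Z$ if there are $k\le|y|$ and $c\in\Gamma$ with
$$d(c,y^{(k)})\le t,\qquad|\nu(c^{-1}z)-k|\le t.$$
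\end{defn}

\begin{prop}\label{prop:caught}
For all $t$, $n_0$ and $\eps>0$ there are a measure-preserving action on some $Z$ and a bounded function $\nu\ge n_0$ such that, for all large $N$, the expected number of $(\nu,t)$-caught points in $B_N$ is at most $\eps|B_N|$.
\end{prop}

\begin{proof}
We first work with stationary paths. Give the space of bi-infinite paths $\omega=(\omega_i)_{i\in\Z}$ in $G$ the average of the Parry measures of the maximal components. A cylinder given by a path $q$ in such a component has measure $\lambda^{-|q|}$ times positive factors depending only on the endpoints of $q$.

Put $g_k=\cL(\omega_{-k}\cdots\omega_{-1})^{-1}$. The map $T(\omega,z)=((\omega_{i-1})_i,\,g_1^{-1}z)$ preserves the product measure $\Prob$. For $\nu\ge t$ let
$$\cE(\nu)=\{(\omega,z):\ |\nu(b^{-1}g_k^{-1}z)-k|\le t\ \text{ for some }k\ge0,\ b\in B_t\}.$$
This event involves finitely many edges, and $\cE(\nu+L)=T^{-L}\cE(\nu)$. We claim that $\Prob(\cE(\nu))$ can be made arbitrarily small.

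By the theorem of Connes and Weiss \cite{CW}, \cite[\S6.3]{BHV}, $\Gamma$ has a weakly mixing action on a space $Z'$ that is not strongly ergodic. So there are $c_1>0$ and arbitrarily almost invariant sets $A\subset Z'$ whose measure $a$ satisfies $a(1-a)\ge c_1$. Given $\nu$ on $Z$, with $\cE=\cE(\nu)$ of measure $\beta>0$, put
$$\nu'(z,z')=\nu(z)+L\,1_A(z').$$
Choose $A$ so that, outside a set of $z'$ of measure $c_1\beta^2/8$, the function $b\mapsto1_A(b^{-1}z')$ is constant on the ball of radius $\max\nu+2t$. Consider the two possible values of $1_A$ at the point $b^{-1}g_k^{-1}z'$ that witnesses $\cE(\nu')$. We find that, up to a set of measure $c_1\beta^2/4$ and for every $L$,
$$\cE(\nu')\subset(\cE\times A^c)\cup T^{-L}(\cE\times A).$$

The measures of the two sets on the right add up to $\beta$. To estimate their intersection, write $1_A=a+\phi$. The term containing $\phi$ is a fixed finite sum of matrix coefficients of $P^{L-L'}$, with $L'$ fixed, for the representation on $L^2(Z)\otimes L^2_0(Z')$. By weak mixing this representation has no nonzero $\Gamma_0$-invariant vectors. So by Theorem \ref{thm:op} the intersection has measure
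$$a(1-a)\Prob(\cE\cap T^{-L}\cE)+o(1)\qquad(L\to\infty).$$
The mean ergodic theorem gives $\limsup_L\Prob(\cE\cap T^{-L}\cE)\ge\beta^2$. For a suitable $L$ we get $\Prob(\cE(\nu'))\le\beta-c_1\beta^2/2$. Iterating from a constant function proves the claim.

We pass to spheres. Take $\nu$ with $\Prob(\cE(\nu))=\beta$ small, and consider $\nu+L_0$ with $L_0\ge n_0$ large. The probability that $y\in S_M$ is $(\nu+L_0,t)$-caught depends only on a window of its path, namely the $\max\nu+t$ edges before the last $L_0$. It equals the conditional probability of $\cE(\nu)$ given these edges.

By \eqref{eq:paths}, the window fails to lie in a maximal component for at most a proportion $C\theta^{L_0}+o(1)$ of $S_M$ as $M\to\infty$. Any given path $q$ in a maximal component occurs as the window of at most $C\lambda^{M-|q|}$ points. So the expected proportion of caught points in $S_M$ is at most $C(\beta+\theta^{L_0})+o(1)$, with $C$ independent of $\nu$ and $t$. Summing over $M\le N$ finishes the proof.
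\end{proof}

\subsection{Summits}
By \eqref{eq:shadow}, choose $t_0$ so that for all $w$ and $n$ fewer than half of the points $y\in S_n$ have $(y|w)\ge t_0$. Choose an integer $R_0>t_0+\delta$ such that every geodesic from $w$ to $y$ meets $B_{R_0}$ whenever $(y|w)\le t_0+\delta$.

For $n\ge R_0$, call $y,y'\in S_n$ \emph{alike} if $d(b,y)=d(b,y')$ for all $b\in B_{R_0}$. The number of equivalence classes is at most a constant $M_0$. Put $\kappa=1/(2M_0)$, and call a class \emph{big} if it has at least $\kappa|S_n|$ points. The union $U_n$ of the big classes contains at least half of $S_n$.

We regard a pair $b=(c,n)$ as a ball with center $c$ and radius $n$. Its \emph{classes} are the translates by $c$ of the big classes. Its \emph{height} is $\hgt(b)=\max\{|y|:\ y\in cU_n\}$, and its \emph{summits} are the points of $cU_n$ attaining this maximum. Put $K_0=4R_0$.

\begin{lem}\label{lem:summit}
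Let $b=(c,n)$.
\begin{enumerate}
\item Some class $Y(b)$ of $b$ consists of summits.
\item For every summit $y$ there is $k\le|y|$ with $d(c,y^{(k)})\le R_0$ and $|k-n|\le R_0$.
\item If $b$ and $(c',n')$ have a common summit and $n'\le n$, then $d(c,c')+n'\le n+K_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $w=c^{-1}$. For $y\in U_n$ we have $|cy|=|w|+n-2(y|w)$. So if $cy$ is a summit, then $(y|w)<t_0$, and every geodesic from $e$ to $cy$ meets $cB_{R_0}$. This gives (2), and (3) follows from (2) by the triangle inequality.

If $y'$ and $y$ are alike, then $(y|y')\ge R_0$, and hence $(y'|w)<t_0+\delta$. Geodesics from $w$ to $y$ and to $y'$ both meet $B_{R_0}$, so $d(w,y')=d(w,y)$. This proves (1).
\end{proof}

Fix $\eps_1>0$ and a large $n_0$. Using Proposition \ref{prop:caught}, choose inductively functions $\nu_i\ge n_0$ on spaces $Z_i$, and integers $N_i$, such that:
\begin{itemize}
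\item for $N\ge N_i$, the expected number of $(\nu_i,R_0+i)$-caught points in $B_N$ is at most $2^{-i}\eps_1|B_N|$;
\item $N_{i+1}>N_i$ and $\min\nu_{i+1}>N_i+i+R_0$.
\end{itemize}
An \emph{environment} consists of a point $(z_i)$ of $\prod_iZ_i$ together with independent uniform labels on $\Gamma$. A ball $(c,n)$ is \emph{marked} if $0\le n-\nu_i(c^{-1}z_i)\le i$ for some $i$. By Lemma \ref{lem:summit}(2),
\begin{equation}\label{eq:few}
\mathbb E\,\#\{y\in B_N:\ y\text{ is a summit of a marked ball}\}\le\eps_1|B_N|\qquad(N_i\le N\le N_i+i).
\end{equation}

\subsection{Linear relations}
Order the marked balls by radius, and break ties by the label of the center. Write $(c',n')\lhd(c,n)$ if the first ball precedes the second and $d(c,c')+n'\le n+K_0$. Each ball has finitely many $\lhd$-predecessors. Almost surely there is no infinite descending chain. Indeed, such a chain would eventually have constant radius, steps of length at most $K_0$ and decreasing labels, and $|B_{K_0}|^k/k!\to0$.

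Put $T_n=\lceil\kappa\lambda^n/2\rceil$. For each marked ball $b=(c,n)$ define recursively
$$w_b=\max\Big\{0,\ T_n-\sum_{b'\lhd b}w_{b'}\Big\}.$$
We also choose recursively a subspace $R_b\subset\F_2^{cU_n}$ of dimension $w_b$ such that
\begin{equation}\label{eq:generic}
r|_Y\notin\sum_{b'\lhd b}R_{b'}|_Y\qquad\text{for every nonzero $r\in R_b$ and every class $Y$ of $b$.}
\end{equation}
All these spaces are viewed inside the space of finitely supported functions $\Gamma\to\F_2$.

It is important that $R_b$ can be chosen from a short list. Suppose $w_b>0$, and put $s=|U_n|$. A uniformly random linear map $\F_2^{w_b}\to\F_2^{U_n}$ fails to give an injection whose translated image satisfies \eqref{eq:generic} with probability at most $M_02^{T_n-\kappa\lambda^n}$. This is at most $1/2$ if $n_0$ is large. There are at most $s2^{s^2}$ ways to prescribe a dimension and a subspace for each big class. So there is a fixed list of $s^3$ square matrices such that, for every prescription that can occur, the first $w_b$ columns of one of them give a solution. Use the first such matrix, translated by $c$. The choice is measurable and equivariant, and for given $(c,n)$ the space $R_b$ has at most $1+|S_n|^4$ possible values.

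Let $R=\sum_bR_b$.

\begin{lem}\label{lem:dim}
This sum is direct. The dimension of $R\cap\F_2^{B_N}$ is at most the number of summits of marked balls in $B_N$.
\end{lem}

\begin{proof}
Let $r=\sum_{b\in\mathcal B}r_b$, where $\mathcal B$ is finite and nonempty and $0\ne r_b\in R_b$. Let $M$ be the greatest height in $\mathcal B$, and let $b$ be the last ball in $\mathcal B$ of that height. If another $r_{b'}$ is nonzero at a point of $Y(b)$, this point is a summit of $b'$. Then $b'$ has height $M$, and $b'\lhd b$ by Lemma \ref{lem:summit}(3). So \eqref{eq:generic} shows that $r$ does not vanish on $Y(b)\subset S_M$. Hence the sum is direct, and
$$\dim\big(R\cap\F_2^{B_N}\big)=\sum_{\hgt(b)\le N}w_b .$$

Go through the balls with $\hgt(b)\le N$ and $w_b>0$ in decreasing order. Select $b$ if $Y(b)$ is disjoint from the sets $Y(b')$ of the balls already selected. By Lemma \ref{lem:summit}(3), every unselected ball is a $\lhd$-predecessor of a selected one. A selected ball $b=(c,n)$ satisfies
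$$w_b+\sum_{b'\lhd b}w_{b'}=T_n\le\kappa\lambda^n\le|Y(b)|.$$
Summing over the selected balls proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
Given the environment, take $m$ independent Haar-random elements of the compact group $R^\perp\subset\F_2^\Gamma$. Let $\mu$ be the resulting invariant measure on $\cA^\Gamma$, where $\cA=\F_2^m$.

Given the environment, $\alpha^{B_N}$ has entropy $\big(|B_N|-\dim(R\cap\F_2^{B_N})\big)\log|\cA|$. By \eqref{eq:few} and Lemma \ref{lem:dim}, $H(B_N)\ge(1-\eps_1)|B_N|\log|\cA|$ for $N$ in arbitrarily long intervals. So
\begin{equation}\label{eq:high}
\int\big(\log|\cA|-h_r^\mu\big)\,d\mu\le\eps_1\log|\cA|\qquad\text{for every }r.
\end{equation}

Next suppose that $b=(e,n)$ is marked, and put $N=n+K_0$. The ball $B_N$ supports $R_b$ and all $R_{b'}$ with $b'\lhd b$. By Lemma \ref{lem:dim} their sum has dimension at least $T_n$. The logarithm of the number of possibilities for this sum is at most
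$$\sum_{n_0\le n'\le n}|B_{N-n'}|\log\big(1+|S_{n'}|^4\big)\le\tfrac14\kappa\lambda^n\log2,$$
provided that $n_0$ is large. Therefore $\alpha^{B_N}$ lies in a set $\Omega_N\subset\cA^{B_N}$, not depending on the environment, with
$$\log|\Omega_N|\le\big(|B_N|-\tfrac14\kappa\lambda^n\big)\log|\cA|\le(1-\tau)|B_N|\log|\cA| .$$
Here $\tau>0$ depends only on $\Gamma$ and its generators.

For every $i$ there are $i+1$ consecutive radii $n$ for which $(e,n)$ is marked. So $\mu$-almost surely, every infinite progression contains infinitely many $N$ with $\alpha^{B_N}\in\Omega_N$. The same is true for almost every ergodic component $\mu_\omega$. Applying \eqref{eq:barron} to $\mu_\omega$ and the uniform law on $\Omega_N$ gives the bound on the lower limit for $\mu_\omega$.

Finally, by \eqref{eq:high} and Lemma \ref{lem:comp}, a set of components of positive measure satisfies
$$\sum_r\int\big(\log|\cA|-h_r^{\mu_\omega}\big)\,d\mu_\omega\le2p\,\eps_1\log|\cA| .$$
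The integrands are nonnegative and $\Gamma_0$-invariant, and the atoms of the $\Gamma_0$-invariant sigma-algebra have $\mu_\omega$-measure at least $1/[\Gamma:\Gamma_0]$. Taking $\eps_1=\eps/(2p[\Gamma:\Gamma_0])$, we get $h_r^{\mu_\omega}\ge(1-\eps)\log|\cA|$ almost everywhere for all $r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} P. Algoet and T. Cover, \emph{A sandwich proof of the Shannon--McMillan--Breiman theorem}, Ann. Probab. 16 (1988).

\bibitem{AK} V. I. Arnold and A. L. Krylov, \emph{Uniform distribution of points on a sphere and certain ergodic properties of solutions of linear ordinary differential equations in a complex domain}, Dokl. Akad. Nauk SSSR 148 (1963).

\bibitem{AL} G. Arzhantseva and I. Lysenok, \emph{Growth tightness for word hyperbolic groups}, Math. Z. 241 (2002).

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

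\bibitem{BY} T. Berger and Z. Ye, \emph{Entropic aspects of random fields on trees}, IEEE Trans. Inform. Theory 36 (1990).

\bibitem{BBR} L. Bowen, A. Bufetov and O. Romaskevich, \emph{Mean convergence of Markovian spherical averages for measure-preserving actions of the free group}, arXiv:1502.01797.

\bibitem{BN} L. Bowen and A. Nevo, \emph{von Neumann and Birkhoff ergodic theorems for negatively curved groups}, arXiv:1303.4109.

\bibitem{Bu} A. Bufetov, \emph{Convergence of spherical averages for actions of free groups}, Ann. of Math. 155 (2002).

\bibitem{BKK} A. Bufetov, M. Khristoforov and A. Klimenko, \emph{Ces\`aro convergence of spherical averages for measure-preserving actions of Markov semigroups and groups}, arXiv:1101.5459.

\bibitem{BKS} A. Bufetov, A. Klimenko and C. Series, \emph{Convergence of spherical averages for actions of Fuchsian groups}, arXiv:1805.11743.

\bibitem{CW} A. Connes and B. Weiss, \emph{Property T and asymptotically invariant sequences}, Israel J. Math. 37 (1980).

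\bibitem{Co} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

\bibitem{Ep} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson and W. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{FN} K. Fujiwara and A. Nevo, \emph{Maximal and pointwise ergodic theorems for word-hyperbolic groups}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem{GH} \'E. Ghys and P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.

\bibitem{GMM} S. Gou\"ezel, F. Math\'eus and F. Maucourant, \emph{Entropy and drift in word hyperbolic groups}, Invent. Math. 211 (2018).

\bibitem{KT} Y. Katznelson and L. Tzafriri, \emph{On power bounded operators}, J. Funct. Anal. 68 (1986).

\bibitem{Ki} J. Kieffer, \emph{A generalized Shannon--McMillan theorem for the action of an amenable group on a probability space}, Ann. Probab. 3 (1975).

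\bibitem{Li} E. Lindenstrauss, \emph{Pointwise theorems for amenable groups}, Invent. Math. 146 (2001).

\bibitem{NP} A. Nevo and F. Pogorzelski, \emph{The Shannon--McMillan--Breiman theorem beyond amenable groups}, Illinois J. Math. 65 (2021).

\bibitem{NS} A. Nevo and E. M. Stein, \emph{A generalization of Birkhoff's pointwise ergodic theorem}, Acta Math. 173 (1994).

\bibitem{Or} D. Ornstein, \emph{On the pointwise behavior of iterates of a self-adjoint operator}, J. Math. Mech. 18 (1968/69).

\bibitem{OW} D. Ornstein and B. Weiss, \emph{The Shannon--McMillan--Breiman theorem for a class of amenable groups}, Israel J. Math. 44 (1983).

\bibitem{PZ} F. Pogorzelski and E. Zimmermann, \emph{Mixing and equipartition for automorphism invariant processes on regular trees}, preprint.

\bibitem{PS} M. Pollicott and R. Sharp, \emph{Ergodic theorems for actions of hyperbolic groups}, Proc. Amer. Math. Soc. 141 (2013).

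\bibitem{Ro} J. Rosenblatt, \emph{Uniqueness of invariant means for measure-preserving transformations}, Trans. Amer. Math. Soc. 265 (1981).

\bibitem{Sc} K. Schmidt, \emph{Amenability, Kazhdan's property T, strong ergodicity and invariant means for ergodic group-actions}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem{Ta} T. Tao, \emph{Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group}, Forum Math. Sigma 3 (2015).

\bibitem{YB} Z. Ye and T. Berger, \emph{Ergodicity, regularity and asymptotic equipartition property of random fields on trees}, J. Combin. Inform. System Sci. 21 (1996).

\end{thebibliography}

\end{document}
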